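\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\M}{\mathfrak M}
\newcommand{\Mo}{\mathfrak M_0}
\newcommand{\Ra}{\mathfrak R}
\newcommand{\Fo}{\mathfrak F}
\newcommand{\hh}{\mathfrak h}
\newcommand{\Hi}{\mathcal H}
\newcommand{\Ki}{\mathcal K}
\newcommand{\Do}{\mathcal D}
\newcommand{\No}{\mathcal N}
\newcommand{\Po}{\mathcal P}
\newcommand{\Ut}{\mathcal U}
\newcommand{\bn}{\mathbf n}
\newcommand{\pp}{\mathsf p}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[Thermalization of a free electron]
{Thermalization of a free electron in non-relativistic QED}
\author{Claude}
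\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider a spinless electron in the translation-invariant model of non-relativistic Quantum Electrodynamics (QED), with the radiation field at positive temperature. There is no external potential and no infrared regularization. The ultraviolet cutoff function is fixed and does not vanish at high frequencies; a Gaussian is admissible. For every value of the finestructure constant and every temperature, we construct the equilibrium state seen from the electron, and prove that every normal state returns to it, in the sense of weak mixing. In particular, the electron forgets its initial velocity, and its displacement is $o(t)$. The inverse renormalized mass, which is close to one at zero temperature and weak coupling, vanishes. No weak coupling, heavy mass or kinetic limit is taken. The proof shows that a conserved observable commutes with the scattering amplitude of photons of very high frequency. Its main ingredient is an averaging argument in non-commutative $L^p$ spaces, which replaces the asymptotic fields of scattering theory.
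\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In this paper, we prove that a freely moving electron in black-body radiation approaches thermal equilibrium. The framework is non-relativistic Quantum Electrodynamics (QED), and the result holds at any coupling and any positive temperature.

The model describes one spinless electron in $\R^3$, minimally coupled to the quantized electromagnetic field. The interaction carries a fixed ultraviolet cutoff. There is no infrared regularization and no external potential, so that the model is translation invariant.

At zero temperature, soft photons change the inertia of the electron only by a finite amount. For small values of the finestructure constant $\alpha$, Chen \cite{ch} proved that the renormalized mass satisfies
\begin{equation}\label{eq:zero}
1<m_{ren}<1+c_0\alpha ,
\end{equation}
uniformly in the infrared regularization; see also \cite{bcfs,fp}. Such bounds enter the construction of scattering states \cite{cfp}, in which the electron keeps a constant velocity for all late times.

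At positive temperature, the opposite behavior has long been expected. Einstein and Hopf \cite{eh} computed the drag that thermal radiation exerts on a moving scatterer, and Pauli \cite{pa} described the equilibrium between free electrons and radiation in terms of Compton scattering. Our aim is to derive the approach to this equilibrium from the Hamiltonian dynamics.

Let $\tau_t$ be the time evolution and $\beta$ the inverse temperature. We construct an equilibrium state $\omega$ on the translation-invariant observables. These include the velocity $v$ of the electron, and the field seen from its position. We prove that
\begin{equation}\label{eq:return}
\lim_{T\to\infty}\frac1T\int_0^T\big|\varrho(\tau_t(B))-\omega(B)\big|\,dt=0
\end{equation}
for every such observable $B$ and every normal initial state $\varrho$. The counterpart of the renormalized mass at positive temperature is given by Kubo's formula for the Drude weight,
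\begin{equation}\label{eq:kubo}
\frac1{m_{ren}(\beta)}:=\lim_{t\to\infty}\frac{\beta}{3t^2}\;\omega\big(|x(t)-x(0)|^2\big).
\end{equation}
For an uncoupled electron, this equals $1$. In contrast to \eqref{eq:zero}, we find
\begin{equation}\label{eq:drude}
\frac1{m_{ren}(\beta)}=0\qquad\text{for all }\alpha>0\text{ and }0<\beta<\infty .
\end{equation}

Return to equilibrium for a \emph{confined} quantum system weakly coupled to a Bose field was proved by Jak\v si\'c and Pillet \cite{jp} and by Bach, Fr\"ohlich and Sigal \cite{bfs}; see also \cite{dj,fm} and the survey \cite{djp2}. These works apply perturbation theory to eigenvalues of the Liouvillian, under a Fermi golden rule condition. For confined classical systems, an ergodic theorem at arbitrary coupling is proved in \cite{jp2}.

For a \emph{mobile} quantum particle, Erd\H os \cite{er} derived a linear Boltzmann equation in a weak coupling limit. The closest results at fixed coupling are those of De Roeck and Fr\"ohlich \cite{df} and De Roeck and Kupiainen \cite{dk}. They treat a heavy particle on a lattice, with an internal degree of freedom, weakly coupled to a thermal Bose field. For that model they prove diffusion, which is more than we do. Their expansions use the lattice, the large mass and the small coupling. We know of no published proof of \eqref{eq:return} or \eqref{eq:drude} for the model considered here, at any $\alpha>0$.

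Our proof shows that there is no conserved observable. Suppose that $X$ is one. We probe it with photons of a very high frequency $\lambda$, and show that $X$ does not detect such a photon before or after it meets the electron. Hence, $X$ commutes with the amplitude for the scattering of the photon. As $\lambda\to\infty$, this amplitude tends to a Fourier component of the charge density, as in X-ray diffraction and in the Kapitza--Dirac effect \cite{kd}. It follows that $X$ commutes with the position of the electron, and then that $X$ is a constant.

The difficulty lies in the first step. The scattering approach to return to equilibrium, which goes back to Robinson \cite{ro}, would use asymptotic fields. But a wave in $\R^3$ decays only like $1/t$, and we have no estimate at positive temperature that keeps a non-relativistic electron off the light cone. Up to time $T$, we can bound Cook's integral only by $\lambda^{-N}$ times a power of $\log T$, for any $N$. We therefore stay at times $T\le\exp(\lambda^m)$. This leaves polynomially many dyadic time scales. On the other hand, photons of frequency $\lambda$ occur in the bath with probability $e^{-\beta\lambda}$, so that exponentially large quantities have to be averaged away. We achieve this by a doubling argument in a non-commutative $L^\pp$ space with $\pp$ close to $1$. It is modeled on Kakutani's proof of the Banach--Saks property \cite{ka}, and uses the sharp convexity inequality of \cite{bcl,rx}.

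\subsubsection*{Notations}
Planck's constant, the speed of light and the bare mass are set equal to $1$. We write $\la s\ra=(1+|s|^2)^{1/2}$, and $f\lesssim g$ if $f\le Cg$. Constants may depend on $\alpha$, $\beta$ and the cutoff function. A commutator of a bounded operator with unbounded ones is understood as a quadratic form.

\section{Definition of the Model}

The one-photon space is $\hh=\{f\in L^2(\R^3;\C^3): k\cdot f(k)=0\}$, and $\pi_k$ is the orthogonal projection of $\C^3$ onto $k^\perp$. Black-body radiation is described by the Araki--Woods representation \cite{aw}. Let $\Fo$ be the symmetric Fock space over $\hh\oplus\hh$, with vacuum $\Omega_f$ and with creation and annihilation operators $b^*$, $b$. Let $n_\beta=(e^{\beta|k|}-1)^{-1}$. For $f\in\hh$ with $\sqrt{n_\beta}f\in\hh$, put
\[
a^*(f)=b^*\big(\sqrt{1+n_\beta}\,f\oplus0\big)+b\big(0\oplus\sqrt{n_\beta}\,\bar f\,\big),
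\qquad a(f)=a^*(f)^* .
\]
Then $\phi(f):=a^*(f)+a(f)=b^*(\mathbf f)+b(\mathbf f)$ with $\mathbf f=\sqrt{1+n_\beta}f\oplus\sqrt{n_\beta}\bar f$.

The Weyl operators $W(f)=e^{i\phi(f)}$ generate a factor $\Ra$, for which $\Omega_f$ is cyclic and separating. The commutant $\Ra'$ is generated by the Weyl operators with the two copies of $\hh$ exchanged. Time and space translations of the free field are generated by
\[
L_f=d\Gamma(\mathfrak l),\quad \mathfrak l=|k|\oplus(-|k|),\qquad\text{and}\qquad P_f=d\Gamma(k\oplus(-k)).
\]

The Hilbert space and the algebra of observables of the coupled system are
\[
\Hi=L^2(\R^3)\otimes\Fo,\qquad \M=\mathcal B(L^2(\R^3))\,\bar\otimes\,\Ra .
\]
Normal states on $\M$ describe an electron in an arbitrary state, together with an arbitrary normal perturbation of the black-body radiation. The vector potential, including the charge, is
\[
A_j(x)=\phi(G_{j,x}),\qquad G_{j,x}(k)=\sqrt\alpha\,\kappa(k)\,|k|^{-1/2}e^{-ik\cdot x}\,\pi_ke_j .
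\]
The ultraviolet cutoff function $\kappa$ is a real, radial Schwartz function. We assume that, for some $\gamma\ge1$,
\begin{equation}\label{eq:kappa}
|\kappa(k)|\ge e^{-|k|^\gamma}\qquad\text{for all large }|k|.
\end{equation}
An example is $\kappa(k)=e^{-k^2/\Lambda^2}$, with any $\Lambda>0$.

With $p=-i\nabla_x$, the velocity, the kinetic energy and the generator of the dynamics are
\[
v=p-A(x),\qquad K=\tfrac12v^2,\qquad L=K+L_f .
\]
Here $K\ge0$ is defined by its quadratic form. Let $N_f=d\Gamma(\la k\ra\oplus\la k\ra)$, and let $\Do$ be the common domain of all products of the $x_j$, the $p_j$ and $N_f$. We show in Lemma \ref{lm:dyn} that $L$ is essentially selfadjoint on $\Do$, and that
\[
\tau_t(B)=e^{itL}Be^{-itL}
\]
defines automorphisms of $\M$.

The translations $\Ut_y=e^{-iy\cdot(p+P_f)}$ commute with $L$. We call $B\in\M$ \emph{homogeneous of degree} $q\in\R^3$ if $\Ut_y^*B\,\Ut_y=e^{iq\cdot y}B$ for all $y$. An example is $e^{iq\cdot x}$. The elements of degree zero form the algebra $\Mo$ of \emph{translation-invariant observables}. It is the crossed product of $\Ra$ by the translations \cite[Ch.~X]{ta}, and is generated by the operators
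\[
e^{iy\cdot p}\qquad\text{and}\qquad W(e^{-ik\cdot x}f).
\]
We refer to $\phi(e^{-ik\cdot x}f)$ as a \emph{comoving field}. The operators $v_j$ and $K$ are affiliated with $\Mo$.

\section{Main Theorem}

\begin{theorem}\label{thm:main}
Assume \eqref{eq:kappa}. For all $\alpha>0$ and $0<\beta<\infty$, the following hold.
\begin{itemize}
\item \underline{A.} There is a unique normal state $\omega$ on $\Mo$ which satisfies the KMS condition for $\tau$ at inverse temperature $\beta$. It is faithful, and all moments of $v$ in $\omega$ are finite.

\item \underline{B.} If $X\in\Mo$ and $\tau_t(X)=X$ for all $t$, then $X$ is a multiple of the identity.

\item \underline{C.} For every normal state $\varrho$ on $\M$ and every $B\in\Mo$,
\[
\lim_{T\to\infty}\frac1T\int_0^T\big|\varrho(\tau_t(B))-\omega(B)\big|\,dt=0 .
\]

\item \underline{D.} The displacement $x(t)-x(0)=\int_0^t\tau_s(v)\,ds$ satisfies
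\[
\lim_{t\to\infty}t^{-2}\,\omega\big(|x(t)-x(0)|^2\big)=0 .
\]
Moreover, for every normal state $\varrho$ on $\M$ and every $\delta>0$,
\[
\lim_{t\to\infty}\varrho\big(\tau_t(\mathbf 1_{\{|x|>\delta t\}})\big)=0 .
\]
\end{itemize}
\end{theorem}

\subsection{Remarks} $\;$

{\em (1)} Part \underline{C.} applies to $B=e^{iy\cdot v}$. Thus the distribution of the velocity tends to its equilibrium value, outside a set of times of density zero. The initial velocity is arbitrary, and may exceed the speed of light.

{\em (2)} The theorem is false in the dipole approximation, where $A(x)$ is replaced by $A(0)$. There, $p$ is conserved and the motion is ballistic at every temperature. The friction is an effect of the momentum exchanged in Compton scattering.

{\em (3)} We obtain no rate of convergence. We do not remove the time average in \underline{C.}, and we do not prove the expected diffusive behavior of the displacement.

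{\em (4)} Condition \eqref{eq:kappa} is not needed for \underline{A.} It ensures that the electron couples to photons of arbitrarily high frequency, however weakly. Cutoff functions with compact support, such as the one in \cite{ch}, are not covered. The electron spin, which is included in \cite{ch}, is not treated here.

\section{The equilibrium state}\label{sec:eq}

In this section, we construct the dynamics and the state $\omega$, and derive bounds on the velocity which are uniform in time.

\subsection{The dynamics}
Let $\No=1+K+x^2+N_f$ and $\|\zeta\|_m=\|\No^m\zeta\|$. We shall also use the approximations
\[
K_n=n(1-e^{-K/n})\in\Mo,\qquad L_n^0=L_f+\frac{p^2}{2n},\qquad L_n=L_n^0+K_n .
\]

\begin{lemma}\label{lm:dyn}
We have $\Do=\bigcap_mD(\No^m)$. The operator $L$ is essentially selfadjoint on $\Do$, and
\begin{equation}\label{eq:growth}
\|e^{-itL}\zeta\|_m\le C_me^{C_m|t|}\|\zeta\|_m .
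\end{equation}
The maps $\tau_t$ are automorphisms of $\M$ which preserve degrees. The algebra $\Mo$ is a factor.
\end{lemma}

\begin{proof}
We use the domain theorem for Pauli--Fierz operators \cite{hh,ma}. In the form given in \cite{ma}, it states that the domain equals that of the uncoupled operator, at any coupling. The coupling functions are required to be divergence free and bounded in $x$, with values in the form domain of $\varpi+\varpi^{-1}$, where $\varpi$ is the boson dispersion. With $\varpi=\la k\ra$, it shows that $\No$ is selfadjoint on $D(p^2+x^2)\cap D(N_f)$.

Consider polynomials in the $x_j$, the $v_j$, and the operators $b^\sharp$ with rapidly decaying test functions translated to $x$. Each of these generators is $\No^{1/2}$-bounded, and polynomials of degree two are $\No$-bounded. Commutation with $\No$ raises the degree by at most one, and $[\No,L]$, $[\No,N_f]$ have degree two. By induction on $m$, a polynomial of degree $d$ maps $D(\No^{m+d/2})$ continuously into $D(\No^m)$. This gives the description of $\Do$, and $\|[\No^m,L]\zeta\|\le C_m\|\zeta\|_m$.

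Nelson's commutator theorem \cite[Thm.~X.37]{rs} now gives essential selfadjointness. The bounded operators $(1+\epsilon\No)^{-1}L(1+\epsilon\No)^{-1}$ obey the same commutator bound, uniformly in $\epsilon$. Gronwall's lemma and the limit $\epsilon\to0$ give \eqref{eq:growth}.

Since $L_n\to L$ on $\Do$, we have $e^{itL_n}\to e^{itL}$ strongly. Conjugation by $e^{itL_n}$ preserves $\M$ and degrees, hence so does $\tau_t$.

Let $Z$ be in the center of $\Mo$. Conjugation by $e^{ix\cdot P_f}$ turns the comoving fields into $\phi(f)$, the total momentum into $p$, and $p$ into $p-P_f$. In this frame, $Z$ is decomposable in $p$, and its fibers lie in $\Ra'$ and commute with $P_f$. They are scalars, because $\Omega_f$ spans the kernel of $P_f$ and separates $\Ra'$. Thus, in the original frame, $Z=z(p+P_f)$. But $Z\in\M$ commutes with $\Ra'$. Applying a field affiliated with $\Ra'$ to $L^2(\R^3)\otimes\Omega_f$ gives $z(p+k)=z(p)$ almost everywhere. So $Z$ is a constant.
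\end{proof}

Let $\Po$ be the algebra of polynomials in the $v_j$ and in the comoving fields whose test function is $G_{j,0}$ times a polynomial in $k$ and $|k|$. Then $[L,\Po]\subset\Po$ on $\Do$. The closures of the elements of $\Po$ are affiliated with $\Mo$. Indeed, $\Mo'$ is generated by the $\Ut_y$ and by Weyl operators in $\Ra'$ which preserve $\Do$.

\subsection{Construction of the KMS state}

\begin{proposition}\label{pr:kms}
There is a unit vector $\Omega\in\Do$ such that $\omega=\la\Omega,\,\cdot\,\Omega\ra$ has the following properties.
\begin{itemize}
\item[(a)] If $B_1$, $B_2$ are homogeneous of opposite degrees, then $\omega(B_1\tau_t(B_2))$ has a bounded analytic extension to $0<\operatorname{Im}t<\beta$, with boundary value $\omega(\tau_t(B_2)B_1)$ at $t+i\beta$.
\item[(b)] For $C'\in\Mo'$,
\[
\|vC'\Omega\|^2\le C\,\|C'\Omega\|^2\Big(1+\log\frac{\|C'\|^2}{\|C'\Omega\|^2}\Big).
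\]
\end{itemize}
\end{proposition}

\begin{proof}
The vector $e^{-\beta p^2/4n}\delta\otimes\Omega_f$ defines on $\Mo$ the trace per unit volume against the product of Maxwell's and Planck's distributions. It satisfies (a) for the dynamics generated by $L_n^0$. Extended by zero to non-zero degrees, it is a KMS functional on the $*$-algebra spanned by the homogeneous elements. We apply Araki's theory of bounded perturbations in the GNS representation of this functional; see \cite[Sect.~5.4]{br} and \cite{djp}. It shows that (a) holds for the dynamics generated by $L_n$ and the vector
\[
\Omega_n=e^{-\beta L_n/2}\,\delta\otimes\Omega_f ,
\]
defined by its Dyson series in $ne^{-K/n}$.

We represent this series by a path integral, as in \cite{hi} at zero temperature. The operators $A_i(x)$, $A_j(y)$ commute, so $e^{-K/n}$ is given by the ordinary Feynman--Kac--It\^o formula. Let $t_1<\dots<t_m$ be a Poisson process of intensity $n$ on $[0,\beta/2]$, and let $S=(m+\beta/2)/n$. Define a clock $t(s)$, $0\le s\le S$, which runs from $0$ to $\beta/2$ at speed $n$ and rests at each $t_j$ for a time $1/n$. Let $c(s)$ be the indicator function of the resting periods. Let $\mathsf x(s)$ be a Brownian bridge from $x$ to $0$ in time $S$, and $p_S$ the heat kernel. The Gaussian formula for products of Weyl operators gives
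\begin{equation}\label{eq:fki}
\Omega_n(x)=\mathbb E\big[\,p_S(x)\,e^{-\mathfrak q/2}\,e^{b^*(\mathbf g)}\Omega_f\,\big],
\end{equation}
where
\[
\mathbf g=-i\int_0^Sc(s)\,e^{-t(s)\mathfrak l}\,\mathbf G_{\mathsf x(s)}\cdot d\mathsf x(s),
\qquad
\mathfrak q=\Big\|\int_0^Sc(s)\,j_{t(s)}G_{\mathsf x(s)}\cdot d\mathsf x(s)\Big\|^2 .
\]
The $j_t$ are maps into an auxiliary Hilbert space, with
\[
\la j_tf,j_{t'}f'\ra=\Big\la f,\frac{\cosh((\beta/2-|t-t'|)|k|)}{\sinh(\beta|k|/2)}f'\Big\ra .
\]
The coherent vector $e^{-\mathfrak q/2}e^{b^*(\mathbf g)}\Omega_f$ has norm at most one, by the KMS bound on products of unitaries at imaginary times.

The vectors $\la k\ra^me^{-t\mathfrak l}\mathbf G_x$ and $j_tG_x$ are continuous in $t\in[0,\beta/2]$, and bounded together with all their $x$-derivatives. Write $\mathsf x(s)=\mathsf x^0(s)+(1-s/S)x$. The bridge $\mathsf x^0$ is the sum of a Brownian motion and a process whose total variation has all moments. By the Burkholder--Davis--Gundy inequality, all $x$-derivatives of $\mathfrak q$ and of $\la k\ra^m\mathbf g$ have moments of every order. Given the clock, these are bounded by polynomials in $x$, $S$ and $1/S$.

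As $n\to\infty$, we have $S\to\beta/2$, $t(s)\to s$ and $\int(1-c)\,ds\to0$ in probability, and the moments of $S^{\pm1}$ stay bounded. Hence $\Omega_n$ converges in norm to the vector \eqref{eq:fki} with $S=\beta/2$, $t(s)=s$ and $c=1$. By the moment bounds, the limit lies in $\Do$. It is non-zero because its vacuum component is positive. Let $\Omega$ be its normalization. Property (a) passes to the limit, since $e^{itL_n}\to e^{itL}$ strongly.

To prove (b), let $\Omega_n'$ be the vector constructed with $K_n/2$ in place of $K_n$. It is given by \eqref{eq:fki} with intensity $n/2$, so it is bounded in $n$. Let $\omega_n$, $\omega_n'$ be the normalized states on $\Mo$. For any normal state $\varrho$, the relative entropies satisfy \cite{djp}
\[
S(\varrho|\omega_n)=S(\varrho|\omega'_n)+\tfrac\beta2\varrho(K_n)+\log\frac{\|\Omega_n\|^2}{\|\Omega_n'\|^2}
\;\ge\;\tfrac\beta2\varrho(K_n)-C .
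\]
Take for $\varrho$ the state of $C'\Omega_n$. Then $\varrho\le\theta\omega_n$ with $\theta=\|C'\|^2\|\Omega_n\|^2/\|C'\Omega_n\|^2$, so $S(\varrho|\omega_n)\le\log\theta$. Since $K_n$ increases to $K$, the limit $n\to\infty$ gives (b).
\end{proof}

A normal KMS state on a factor is faithful and unique \cite[Sect.~5.3]{br}. This proves part \underline{A.} of Theorem \ref{thm:main}.

For $D\in\Mo$, define the normal functional
\[
h_D(Y)=\la\Omega,YJD^*J\Omega\ra,\qquad Y\in\Mo ,
\]
where $J$ is the modular conjugation in the GNS representation of $\omega$. If $D\ge0$, then $0\le h_D\le\|D\|\omega$. If $D$ is analytic for $\tau$, then $h_D(Y)=\omega(Y\tau_{i\beta/2}(D))$. By (a), analytic elements $B_1$, $B_2$ of the same degree satisfy
\begin{equation}\label{eq:dens}
\omega(B_1^*YB_2)=h_D(Y),\qquad D=\tau_{-i\beta/2}(B_2)\,\tau_{-i\beta/2}(B_1)^* .
\end{equation}

\subsection{Test vectors}
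Let $\Ki=L^2(\R^3_y;\Hi)$, on which operators on $\Hi$ act pointwise in $y$. We keep the notations $\|\cdot\|_m$ and $\Do$ for this space. For $\zeta\in\Ki$, let $|\zeta|_\omega$ be the least constant such that
\[
\|Y\zeta\|\le|\zeta|_\omega\,\|Y\Omega\|\qquad\text{for all }Y\in\Mo .
\]
This is a norm on the set where it is finite, and it is invariant under $e^{itL}$. We have
\begin{align}
\|P\zeta\|&\le|\zeta|_\omega\|P\Omega\|&&\text{if $P$ is closed and affiliated with }\Mo,\label{eq:D1}\\
|B\zeta|_\omega&\le\|\tau_{-i\beta/2}(B)\|\,|\zeta|_\omega&&\text{if $B$ is homogeneous and analytic},\label{eq:D2}\\
\|\tau_t(v)\zeta\|&\lesssim\delta\,\big(1+\log(\theta/\delta)\big)^{1/2}&&\text{if }\|\zeta\|\le\delta\le\theta,\ |\zeta|_\omega\le\theta .\label{eq:D3}
\end{align}
The first bound follows from the spectral theorem for $|P|$, and the second from \eqref{eq:dens}. For the third, note that the functional defined by $e^{-itL}\zeta$ on $\Mo$ is that of a vector $C'\Omega$ with $\|C'\|\le\theta$, and use Proposition \ref{pr:kms}(b).

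For $B\in\M$, let $\Lambda(B)$ be the function $y\mapsto B\,\Ut_y\Omega$. Suppose that $B_i=\int B_i(q)\,dq$, where $B_i(q)$ has degree $q$, and is bounded and compactly supported in $q$. Plancherel's theorem gives
\begin{equation}\label{eq:planch}
\la\Lambda(B_1),Y\Lambda(B_2)\ra=(2\pi)^3\int\omega\big(B_1(q)^*YB_2(q)\big)\,dq,\qquad Y\in\Mo .
\end{equation}

\begin{definition}
A test vector is a finite linear combination of vectors
\[
\Lambda\Big(\int g(t)\,\tau_t\big(F(x)\,W(e^{-ik\cdot x}f)\,e^{iy'\cdot p}\big)\,dt\Big),
\]
where $g$ is a Gaussian, $\widehat F\in C_c^\infty(\R^3)$, $y'\in\R^3$, and $f\in\hh\cap C_c^\infty(\R^3\setminus\{0\})$.
\end{definition}

By \eqref{eq:planch} and \eqref{eq:dens}, a test vector $\xi$ has $|\xi|_\omega<\infty$. In particular,
\begin{equation}\label{eq:mom}
\sup_t\|\tau_t(P)\xi\|<\infty\qquad\text{for all }P\in\Po .
\end{equation}
Moreover, $\xi\in\Do$. This follows from \eqref{eq:growth}, from $\Omega\in\Do$, and from the identities $\Ut_y^*F(x)\Ut_y=F(x+y)$, since $\|F(x+y)\zeta\|_m\lesssim\la y\ra^{-l}\|\zeta\|_{m+l}$ for all $l$.

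Letting $g$ tend to $\delta$ shows that the closure of the test vectors is invariant under the generators of $\M$. Since $\M$ is a factor, it acts faithfully on this subspace. Thus, \emph{an element of $\M$ whose matrix elements between test vectors vanish is zero.}

The next lemma bounds the velocity at all times after a large transfer of momentum.

\begin{lemma}\label{lm:hot}
Let $\xi$ be a test vector, $P\in\Po$, $\lambda\ge1$ and $\theta\ge2$. Let $w$ be a function with $\widehat w$ supported in $|k|\le2\lambda$, with $\|w\|_\infty\le\delta$ and $\|\widehat w\|_{L^1}\le\theta\delta$. Then
\[
\sup_{s,t}\|\tau_t(v)\,\tau_s(w(x)P)\,\xi\|\le C_{P,\xi}\,\lambda^2\delta\,(\log\theta)^{1/2}.
\]
\end{lemma}

\begin{proof}
Let $Q=w(x)P$. Take a Littlewood--Paley decomposition $\sum_{j\ge0}\widehat\chi_j=1$ of the real line, and put $Q_j=\int\chi_j(r)\tau_{s+r}(Q)\,dr$. We have
\begin{equation}\label{eq:comm}
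i[L,wP]=\big(\nabla w\cdot v-\tfrac i2\Delta w\big)P+w\,i[L,P].
\end{equation}
By Bernstein's inequality, \eqref{eq:mom} and one integration by parts in $r$, we find $\|Q_j\xi\|\lesssim2^{-j}\lambda^2\delta$.

Split $P=\sum_{m\ge0}P^{(m)}$ according to the dyadic spectral intervals of $|P|$. Then $P^{(m)}\in\Mo$ and $\|P^{(m)}\|\le2^m$. Also $\|P^{(m)}\Omega\|\lesssim2^{-m}$, because $\Omega\in D(P^*P)$. The corresponding pieces of $Q_j$ satisfy
\[
\|Q_j^{(m)}\xi\|\lesssim2^{-m}\delta,\qquad|Q_j^{(m)}\xi|_\omega\lesssim\theta\delta\,2^me^{C2^j}.
\]
The second bound follows from \eqref{eq:D2}, applied to each Fourier component of $w$.

The sum over $m\le j$ differs from $Q_j\xi$ by $O(2^{-j}\delta)$, so its norm is $O(2^{-j}\lambda^2\delta)$. Apply \eqref{eq:D3} to this sum, and separately to each term with $m>j$. This gives
\[
\|\tau_t(v)Q_j\xi\|\lesssim2^{-j}\lambda^2\delta\,(2^j+\log\theta)^{1/2}.
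\]
Summation over $j$ proves the lemma.
\end{proof}

\subsection{Organization of the proof}
\begin{itemize}
\item In Section \ref{sec:probe}, we introduce fields of frequency $\lambda\gg1$ and compute their commutators. We then state the main technical result, Theorem \ref{thm:blind}. It asserts that conserved observables do not detect these fields.
\item In Section \ref{sec:blind}, we prove Theorem \ref{thm:blind}.
\item In Section \ref{sec:main}, we deduce that conserved observables commute with the charge density, and complete the proof of Theorem \ref{thm:main}.
\end{itemize}

\section{High frequency probes}\label{sec:probe}

From now on, $\lambda$ is large and $S_\lambda=\{\lambda/2\le|k|\le2\lambda\}$. Constants may depend on the test vectors and on the integers $M$, $N$ below. They do not depend on $\lambda$, on the probes, or on time.

\subsection{Probes}
A \emph{probe} is a solution of the wave equation of the form
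\[
u(t,x)=\sum_\pm\int\widehat u_\pm(k)\,e^{\pm i(k\cdot x-|k|t)}\,dk,\qquad k\cdot\widehat u_\pm(k)=0,
\]
with $\widehat u_\pm\in C^2$ supported in $S_\lambda$. We put $|u|=\max\|\widehat u_\pm\|_{C^2}$. The dispersive estimate for the wave equation gives
\begin{equation}\label{eq:disp}
\|\partial_t^ju(t)\|_\infty\lesssim\lambda^{4+j}\la t\ra^{-1}|u| .
\end{equation}
By \eqref{eq:kappa}, we may divide by $\kappa$ on $S_\lambda$. Define $f_\pm$ by
\[
\sqrt\alpha\,\kappa|k|^{-1/2}f_+=\widehat u_+,\qquad\sqrt\alpha\,\kappa|k|^{-1/2}f_-=\overline{\widehat u_-},
\]
so that $\|f_\pm\|_{C^2}\le e^{C\lambda^\gamma}|u|$. Let
\[
\Phi_t(u)=\tau_t\big(ia^*(e^{-it|k|}f_+)-ia(e^{-it|k|}f_-)\big).
\]
This is linear in $u$, with $\Phi_t(u)^*=\Phi_t(\bar u)$ on $\Do$. It commutes with $\tau_t(x)$, and $[\Phi_t(u),\tau_t(v)]=i\tau_t(u(t,x))$. Hence, on $\Do$,
\begin{equation}\label{eq:eom}
\frac d{dt}\Phi_t(u)=J_u(t):=\tau_t\big(u(t,x)\cdot v\big),\qquad[\Phi_t(u'),J_u(t)]=i\,\tau_t(u\cdot u').
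\end{equation}
The commutator $c(u',u)=[\Phi_t(u'),\Phi_t(u)]$ is a number which does not depend on $t$.

We average over a unit time interval. With $g_0(t)=\pi^{-1/2}e^{-t^2}$, let
\[
\Phi^s(u)=\int g_0(t-s)\,\Phi_t(u)\,dt,\qquad\theta_s(r)=\int_{-\infty}^rg_0(t-s)\,dt .
\]
By \eqref{eq:growth}, $\Phi^s(u)$ maps $\Do$ into itself, and
\begin{equation}\label{eq:diff}
\Phi^t(u)-\Phi^s(u)=\int(\theta_s-\theta_t)(r)\,J_u(r)\,dr .
\end{equation}
For a Schwartz function $U(t,x)=\int\widehat U(q,\nu)\,e^{i(q\cdot x-\nu t)}\,dq\,d\nu$, we define the smeared charge density
\[
\rho(U)=\int\tau_t\big(U(t,x)\big)\,dt\;\in\M .
\]

\subsection{Non-resonance}
An electron which absorbs momentum of size $\lambda$ gains kinetic energy of size $\lambda^2$, whereas a probe supplies only $\lambda$. We use this mismatch to integrate by parts in time.

A \emph{vertex} is a family $Q(r)=\tau_r\big(w_0(r,x)+\sum_jw_j(r,x)v_j\big)$ whose \emph{amplitudes} $w_i(r,\cdot)$ have Fourier support in $S_\lambda$. A function $E$, tending to zero at infinity, is an \emph{envelope} of $Q$ if, for all $l$,
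\[
\|\partial_r^lw_i(r)\|_\infty+\la r\ra^{-1}\|\partial_r^l\widehat w_i(r)\|_{L^1}\le C_l\lambda^lE(r).
\]
Let $\sigma$ be a homogeneous function on $\R^3\setminus\{0\}$, smooth and of degree $d$. We say that $\sigma(-i\nabla)\partial_r^lw_i$ is \emph{derived} from $w_i$, with \emph{order} $d+l$. Its supremum is $O(\lambda^{d+l}E(r))$.

\begin{lemma}\label{lm:nonres}
Let $Q$ be a vertex with envelope $E$, and let $N\ge3$. Then
\[
Q(r)=\frac d{dr}\widetilde Q(r)+R(r)\qquad\text{on }\Do .
\]
Here $\widetilde Q$ and $R$ are linear in $Q$. They are finite sums of terms $\tau_r(w(r,x)P)$, with $P\in\Po$ and $w$ derived from an amplitude. Up to terms of order $\le-3$, $\widetilde Q$ is obtained by applying $2i\Delta^{-1}$ to the amplitudes of $Q$. For every test vector $\xi$,
\begin{equation}\label{eq:R}
\|R(r)\xi\|+\sup_t\|\tau_t(v)R(r)\xi\|\lesssim\lambda^{2-N}E(r)\log(2+|r|).
\end{equation}
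\end{lemma}

\begin{proof}
Given a term $wP$, put $\tilde w=2i\Delta^{-1}w$. By \eqref{eq:comm},
\[
\tau_r(wP)=\frac d{dr}\tau_r(\tilde wP)-\tau_r\big((\partial_r\tilde w+\nabla\tilde w\cdot v)P+\tilde w\,i[L,P]\big).
\]
The last expression consists of terms of the same type, whose order is lower by at least one. After $N$ iterations, the remainder has order $\le-N$. The bound \eqref{eq:R} follows from \eqref{eq:mom} and Lemma \ref{lm:hot}.
\end{proof}

Consider a double integral of a product of two vertices, applied to $\xi$. We integrate by parts in the factor which acts first, and bound the other factor by its envelope times $1+|v|$. For vertices $Q_1$, $Q_2$, this gives
\begin{equation}\label{eq:two}
\iint_{\pm(r-r')>0}[Q_1(r),Q_2(r')]\,\xi\,dr\,dr'=\pm\int\big(Q_1\widetilde Q_2+Q_2\widetilde Q_1\big)(r)\,\xi\,dr+\mathrm{err},
\end{equation}
where
\[
\|\mathrm{err}\|\lesssim\lambda^{2-N}\iint_{\pm(r-r')>0}E_1(r)E_2(r')\log(2+|r|+|r'|)\,dr\,dr' .
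\]
The identity holds whenever the last integral is finite.

We apply this to $J_u$, multiplied by $\theta_s$, $1-\theta_t$ or $\theta_s-\theta_t$. If $|u|\le1$, an envelope is $\lambda^4\la r\ra^{-1}$, times a factor which decays exponentially in the distance to $[s,\infty)$, $(-\infty,t]$ or the interval between $s$ and $t$, respectively.

In particular, let $|s|,|t|\le T$ with $T\ge2$, and let $Z$ and $Z'$ be operators of the form \eqref{eq:diff} with $|u|\le1$. There are no boundary terms, and so
\begin{equation}\label{eq:Z}
\|Z\xi\|+\|Z'Z\xi\|\lesssim\lambda^{10-N}\log^3T .
\end{equation}
The same holds if $Z$ or $Z'$ is the integral of a vertex with envelope $\la r\ra^{-2}$.

\begin{lemma}\label{lm:comm}
Let $|u|,|u'|\le1$ and $|s|,|t|\le T$, with $T\ge2$. For every test vector $\xi$,
\begin{multline*}
[\Phi^s(u'),\Phi^t(u)]\,\xi=c(u',u)\,\xi+i\int(\theta_s-\theta_t)(r)\,\tau_r(u\cdot u')\,\xi\,dr\\
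+\int\mathcal C(r)\,\xi\,dr+O\big(\lambda^{10-N}\log^3T\big).
\end{multline*}
Here $\mathcal C(r)$ is bilinear in $u$, $u'$, and is a finite sum of terms $\vartheta(r)\,\tau_r(ww'P)$. In each of them $P\in\Po$, the functions $w$, $w'$ are derived from components of $u$, $u'$ with total order $\le-1$, and $|\vartheta(r)|\lesssim e^{-\operatorname{dist}(r,I)}$, where $I$ is the interval between $s$ and $t$.
\end{lemma}

\begin{proof}
By \eqref{eq:eom}, at sharp times,
\[
[\Phi_s(u'),\Phi_t(u)]=c(u',u)+i\int_s^t\tau_r(u\cdot u')\,dr+\int_s^tdr\int_s^rdr'\,[J_u(r),J_{u'}(r')].
\]
After averaging over $s$ and $t$, the double integral becomes
\[
\iint_{r>r'}\big[((1-\theta_t)J_u)(r),(\theta_sJ_{u'})(r')\big]
+\iint_{r<r'}\big[(\theta_tJ_u)(r),((1-\theta_s)J_{u'})(r')\big].
\]
Now use \eqref{eq:two}. The amplitudes in $\widetilde Q_i$ have order $\le-2$. Commuting the factor $v$ of the other vertex through them raises the order by at most one.
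\end{proof}

\subsection{The main technical result}
For a unit vector $\bn$ and a fixed $U$ with $\widehat U\in C_c^\infty(\R^4)$, let
\begin{equation}\label{eq:Ul}
U_\lambda(t,x)=e^{-i\lambda(\bn\cdot x-t)}\,e^{-t^2/\lambda^{2\gamma}}\,U(t,x).
\end{equation}
Then $\tau_r(U_\lambda(r,x))$ is a vertex with envelope $\la r\ra^{-2}$. By the Gaussian factor and \eqref{eq:growth}, $\rho(U_\lambda)$ maps $\Do$ into itself.

\begin{theorem}\label{thm:blind}
Let $X\in\Mo$ be conserved, and let $\xi$, $\eta$ be test vectors. Let $M\ge1$ and $T_0=\lambda^{M+8}$. Let $u$, $u'$ be probes with $|u|,|u'|\le1$, and let
\[
V=\Phi^{\mp T_0}(u')\qquad\text{or}\qquad V=\rho(U_\lambda).
\]
Then, for large $\lambda$,
\[
\big|\big\la\eta,\big[V,[\Phi^{\pm T_0}(u),X]\big]\xi\big\ra\big|\lesssim\lambda^{-M}\|X\| .
\]
\end{theorem}

Note that $\|\Phi^{\pm T_0}(u)\xi\|$ can be exponentially large in $\lambda$, since $u$ was divided by $\kappa$.

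\section{Proof of Theorem \ref{thm:blind}}\label{sec:blind}

We treat the upper signs. For the lower signs, one replaces $T$ by $-T$ throughout. Define a normal functional on $\Mo$ by
\[
h(Y)=\big\la\eta,\big[V,[\Phi^{T_0}(u),Y]\big]\xi\big\ra ,
\]
and let $d=\lambda^{-M}$. We call a quantity \emph{tame} if it is bounded by $\exp(\lambda^m)$ for large $\lambda$, where $m$ depends only on $\gamma$ and $M$. The letter $H$ denotes tame quantities. By \eqref{eq:growth}, the operators $V$ and $\Phi^{T_0}(u)$ have tame bounds between the norms $\|\cdot\|_l$. The integer $N$ is chosen at the end of the proof.

\subsection{Observables in the distant future}
We measure the sensitivity of $Y\in\Mo$ to probes at time $T$ by
\[
\iota_T(Y)=\sup\big|\la\zeta',[\Phi^T(w),Y]\zeta\ra\big| .
\]
The supremum is taken over probes $w$ with $|w|\le1$, over $\zeta\in\{\xi,\eta\}$, and over unit vectors $\zeta'\in\Do$.

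\begin{lemma}\label{lm:far}
If $Y=Y^*\in\Mo$, $\|Y\|\le1$ and $T\ge T_0$, then
\[
|h(Y)|\lesssim d+\lambda^{10-N}\log^3T+\big(H+\log^3T\big)\,\iota_T(Y).
\]
\end{lemma}

\begin{proof}
Let $Z=\Phi^T(u)-\Phi^{T_0}(u)$. Then
\[
[V,[\Phi^{T_0}(u),Y]]=[V,[\Phi^T(u),Y]]-[V,[Z,Y]].
\]
In the matrix element of the first term, $V$ acts on one test vector and $[\Phi^T(u),Y]$, or its adjoint, on the other. So this term is bounded by $H\iota_T(Y)$. If $V=\rho(U_\lambda)$, all four terms of $[V,[Z,Y]]$ are bounded by \eqref{eq:Z}.

If $V=\Phi^{-T_0}(u')$, write $V=\Phi^T(u')-Z'$. By the Jacobi identity,
\[
[V,[Z,Y]]=[[\Phi^T(u'),Z],Y]+[Z,[\Phi^T(u'),Y]]-[Z',[Z,Y]].
\]
The last term is bounded by \eqref{eq:Z}. For $N\ge10$, the second is $O(\iota_T(Y)\log^3T)$. For the first, apply Lemma \ref{lm:comm} with $(s,t)=(T,T)$ and $(T,T_0)$. The constants $c(u',u)$ cancel. By \eqref{eq:disp} and \eqref{eq:mom}, the single integrals are bounded by
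\[
C\lambda^8\int\la r\ra^{-2}e^{-(T_0-r)_+}\,dr\lesssim\lambda^8/T_0=d .
\]
This bounds $[\Phi^T(u'),Z]\xi$, and its adjoint applied to $\eta$ is treated in the same way.
\end{proof}

\subsection{A regular density}
For a real probe $w$, let $W_t(w)=e^{i\Phi_t(w)}$. Conjugation by $W_t(w)$ shifts $\tau_t(v)$ by $\tau_t(w)$. Hence $\frac d{dt}W_t=iW_t\,\tau_t(w\cdot v+\frac12w^2)$ on $\Do$. If $|w|\le1$ and $0<s\le\lambda^{-4}$, then by \eqref{eq:disp},
\begin{equation}\label{eq:W}
\|(W_t(sw)-W_{t'}(sw))\zeta\|\lesssim s\lambda^4\,\Big|\int_{t'}^t\big(\|\zeta\|+\|\tau_r(v)\zeta\|\big)\frac{dr}{\la r\ra}\Big| .
\end{equation}
By pairing with vectors in $\Do$, this holds for every $\zeta$ for which the right side is finite.

\begin{lemma}\label{lm:dens}
There is an analytic $D\in\Mo$ with $\|h-h_D\|\le d$ and $\|\tau_z(D)\|\le H$ for $|\operatorname{Im}z|\le\beta$, which has the following property. For $w$ and $s$ as above, all $t,t'\in\R$ and all $\zeta\in\Ki$,
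\begin{equation}\label{eq:lip}
\|[W_t(sw),\tau_{t'}(D)]\zeta\|\le sH\,|\zeta|_\omega\Big(\frac1{\la t'\ra}+\Big|\int_{t'}^t\frac{dr}{\la r\ra}\Big|\Big).
\end{equation}
The same bound holds for $D^*$.
\end{lemma}

\begin{proof}
\emph{Step 1: Elementary operators.} We call $B$ \emph{elementary} if
\[
B=\int g(t)\,\tau_t(\Xi)\,dt,\qquad\Xi=e^{iq\cdot x}\,W(e^{-ik\cdot x}f)\,e^{iy\cdot p}.
\]
Here $q$, $y$, the radius of the support of $f$ and $\|f\|_{C^2}$ are required to be tame. The function $g$ is entire, with $|g(t)|\le H\exp(-|\operatorname{Re}t|^2/\log H)$ for $|\operatorname{Im}t|\le2\beta$. Such a $B$ is analytic and has degree $q$. Its adjoint has the same form, and so has $\tau_z(B)$, with $g$ replaced by $g(\cdot-z)$.

We claim that for $B$, and for $\tau_{\pm i\beta/2}(B)$ in its place,
\begin{equation}\label{eq:lip0}
\|[W_{t'}(sw),\tau_{t'}(B)]\zeta\|\le sH\,|\zeta|_\omega\la t'\ra^{-1}.
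\end{equation}
Abbreviate $W_t=W_t(sw)$, and write
\[
[W_{t'},\tau_{t'+t}(\Xi)]=[W_{t'+t},\tau_{t'+t}(\Xi)]+[W_{t'}-W_{t'+t},\tau_{t'+t}(\Xi)].
\]
By the Weyl relations, the first commutator is bounded by $s$ times the supremum of a free wave at time $t'+t$. The Fourier transform of this wave is supported in $S_\lambda$ and has tame $C^2$ norm. So the first commutator has norm at most $sH\la t'+t\ra^{-1}$.

For the second commutator we use \eqref{eq:W}. The operator $\Xi^*\tau_r(v_j)\Xi$ is affiliated with $\Mo$. By \eqref{eq:D1} and \eqref{eq:growth},
\[
\|\tau_{t'+t+r}(v)\,\tau_{t'+t}(\Xi)\,\zeta\|\le|\zeta|_\omega\|\tau_r(v)\,\Xi\,\Omega\|\le He^{C|r|}|\zeta|_\omega .
\]
Here only $|r|\le|t|$ occurs. Since $\la t'+r\ra^{-1}\le2\la r\ra\la t'\ra^{-1}$, integration against $g$ gives \eqref{eq:lip0}. By the Leibniz rule and \eqref{eq:D2}, this bound extends to products of a fixed number of elementary operators.

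\emph{Step 2: Approximation.} Call an operator \emph{simple} if it has the form $\int B(q)\,dq$, over a ball of tame radius, where $B(q)$ is a series of elementary operators of degree $q$ whose coefficients have a tame $\ell^1$ norm. Test vectors have the form $\Lambda(B)$ with $B$ simple, and $\rho(U_\lambda)$ is simple. We show that $\Phi^{\pm T_0}(u)$ can be approximated by simple operators, with an error $1/H$ for any prescribed tame $H$, as maps between the norms $\|\cdot\|_l$.

It suffices to consider $\int g_0(t\mp T_0)\,\tau_t(a^*(e^{-it|k|}f))\,dt$ and its adjoint. Expanding the exponential, we write this operator as $\sum_j\int g_j(t)\,\tau_t(a^*(f_j))\,dt$, with
\[
f_j=\Big(\frac{|k|}{2\lambda}\Big)^jf,\qquad g_j(t)=g_0(t\mp T_0)\,\frac{(-2i\lambda t)^j}{j!}.
\]
We have $|g_j(t)|\le2^{-j}e^{4\lambda|t|}|g_0(t\mp T_0)|$ and $\|f_j\|_{C^2}\lesssim(1+j)^2\|f\|_{C^2}$.

Next, multiply $a^*(f_j)$ by $\chi_R(x)=\chi(x/R)$, where $\widehat\chi\in C_c^\infty$ and $\chi(0)=1$. The resulting error is $O(H/R)$. With $\chi_R=\int\widehat\chi_R(q)e^{iq\cdot x}dq$, we have
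\[
\chi_R(x)\,a^*(f_j)=\int e^{iq\cdot x}\,a^*(e^{-ik\cdot x}f_{j,q})\,dq,\qquad f_{j,q}(k)=\widehat\chi_R(q-k)f_j(k).
\]
Each $a^*$ on the right is a linear combination of two comoving fields $\phi$. Replace these by $(e^{i\epsilon\phi}-1)/i\epsilon$. This gives a simple operator, with a further error $O(\epsilon HR^C)$. Choose first $R$ and then $1/\epsilon$ tame and large enough.

\emph{Step 3: The density.} The functional $h(Y)$ is a sum of four terms $\pm\la\zeta_1,Y\zeta_2\ra$. Each $\zeta_i$ is a test vector multiplied by at most two of $V$, $\Phi^{T_0}(u)$ and their adjoints. By Step 2, it can be approximated in norm by $\Lambda(B_i)$, with $B_i$ a product of at most three simple operators. We choose the accuracy so that the total error in $h$ is at most $d$.

By \eqref{eq:planch} and \eqref{eq:dens}, the approximating functional is $h_D$, where $D$ is a sum of four terms
\[
\pm(2\pi)^3\int\tau_{-i\beta/2}(B_2(q))\,\tau_{-i\beta/2}(B_1(q))^*\,dq .
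\]
Thus $D$ is a superposition, with tame total weight, of products of at most six of the operators considered in Step 1. This gives the bound on $\tau_z(D)$, and \eqref{eq:lip} for $t=t'$. For $t\ne t'$, add $[W_t-W_{t'},\tau_{t'}(D)]\zeta$. This is bounded by \eqref{eq:W} and \eqref{eq:D1}, since $|\tau_{t'}(D)\zeta|_\omega\le H|\zeta|_\omega$ by \eqref{eq:D2}.
\end{proof}

\subsection{Averaging}
We may assume that $X=X^*$. Since $h_D(Y)=\overline{h_{D^*}(Y)}$ for $Y=Y^*$, we may replace $D$ by its real or imaginary part. Then $D=D^*$, the bounds on $D$ in Lemma \ref{lm:dens} remain true, and $|h_D(Y)|$ obeys the bound of Lemma \ref{lm:far}. It remains to show that $|h_D(X)|\lesssim d\|X\|$.

From now on, fix a tame $H\ge T_0$ which bounds all tame quantities in Lemmata \ref{lm:far} and \ref{lm:dens}. Note that $H\ge1/d$. Let $\mu_0$ be the centered Gaussian measure of width $H^3$. We consider probability measures $\mu$ which are convolutions of $\mu_0$ with a finitely supported measure, and put
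\[
D_\mu=\int\tau_t(D)\,d\mu(t),\qquad\ell(\mu)=1+\int|t|\,d\mu(t).
\]
Then $h_{D_\mu}(X)=h_D(X)$, because $X$ is conserved. Moreover, by the smoothness of $\mu_0$,
\begin{equation}\label{eq:central}
\|D_\mu\|\le H,\qquad\|\tau_{\pm i\beta/2}(D_\mu)-D_\mu\|\le d .
\end{equation}

\begin{lemma}\label{lm:sep}
Let $T=H^8\ell(\mu)$. Assume that $\log^3T\le H$ and $\lambda^{10-N}\log^3T\le d$. Then
\[
\|h_{D_\mu}-h_{\tau_{-T}(D_\mu)}\|\ge\|h_{D_\mu}\|-C_1d .
\]
\end{lemma}

\begin{proof}
Let $F$ be the convolution of $\operatorname{sign}(y)\mathbf 1_{\{|y|\le2H\}}$ with the normalized Gaussian of width $d$. Then
\[
|F|\le1,\qquad yF(y)\ge|y|-Cd\ \text{ for }|y|\le H,\qquad|\widehat F(\sigma)|\lesssim He^{-d^2\sigma^2/2}.
\]
Put $Y=F(D_\mu)$. By splitting $D_\mu$ into its positive and negative parts, and by \eqref{eq:central},
\begin{equation}\label{eq:norming}
\|h_{D_\mu}\|\le\omega(|D_\mu|)\le\omega(YD_\mu)+Cd\le h_{D_\mu}(Y)+Cd .
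\end{equation}
On the other hand,
\[
h_{\tau_{-T}(D_\mu)}(Y)=h_D(Y'),\qquad Y'=\int\tau_{T-t}(Y)\,d\mu(t).
\]
We estimate $\iota_T(Y')$. We have $\tau_{T-t}(Y)=F(\widetilde D)$, where $\widetilde D=\int\tau_{T-t+t'}(D)\,d\mu(t')$. For bounded $W$,
\[
[W,e^{i\sigma\widetilde D}]=i\int_0^\sigma e^{i(\sigma-\sigma')\widetilde D}\,[W,\widetilde D]\,e^{i\sigma'\widetilde D}\,d\sigma' .
\]
By \eqref{eq:D2} and \eqref{eq:central}, $|e^{i\sigma'\widetilde D}\zeta|_\omega\le e^{d|\sigma'|}|\zeta|_\omega$. Take $W=W_{T+t''}(sw)$ and apply \eqref{eq:lip}. The bracket in \eqref{eq:lip} is bounded by
\[
C\,(1+|t|+|t'|+|t''|)\,\frac{\log T}{T}.
\]
Integrate against $\widehat F(\sigma)$, using $\int|\sigma|e^{d|\sigma|}|\widehat F(\sigma)|\,d\sigma\lesssim H/d^2\le H^3$. Then divide by $s$ and let $s\to0$. Finally, average over $t$, $t'$ and $t''$, the last with the weight $g_0$. A complex probe is split into its real and imaginary parts. We obtain
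\[
\iota_T(Y')\lesssim H^4\,\ell(\mu)\,\frac{\log T}{T}\le H^{-3}.
\]
Lemma \ref{lm:far} now gives $|h_D(Y')|\lesssim d$. Together with \eqref{eq:norming}, this proves the claim.
\end{proof}

We use the following facts. The map $D\mapsto h_D$ embeds $\Mo$ into its predual. Let $\|D\|_\pp$ be the norm of the complex interpolation space between the two, so that $\|D\|_1=\|h_D\|$. It is invariant under $\tau_t$, and
\begin{equation}\label{eq:interp}
\|D\|_1\le\|D\|_\pp\le\|D\|_1^{1/\pp}\,\|D\|^{1-1/\pp}.
\end{equation}
Kosaki \cite{ko} proved that this space is isometric to Haagerup's space $L^\pp(\Mo)$. For $1<\pp\le2$, the latter satisfies
\begin{equation}\label{eq:bcl}
\Big\|\frac{a+a'}2\Big\|_\pp^2+(\pp-1)\Big\|\frac{a-a'}2\Big\|_\pp^2\le\frac{\|a\|_\pp^2+\|a'\|_\pp^2}2 .
\end{equation}
This inequality is due to Ball, Carlen and Lieb \cite{bcl} for Schatten classes, and to Ricard and Xu \cite{rx} for arbitrary von Neumann algebras.

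Choose $1-1/\pp=1/\log(H/d)$. We may take $C_1\ge1$. Define recursively
\[
T_j=H^8\ell(\mu_j),\qquad\mu_{j+1}=\mu_j*\tfrac12(\delta_0+\delta_{-T_j}),\qquad D_j=D_{\mu_j}.
\]
Then $D_{j+1}=\frac12(D_j+\tau_{-T_j}(D_j))$ and $\ell(\mu_{j+1})\le H^9\ell(\mu_j)$.

Let $j_0=C_2\log^2H$, with an absolute const $C_2$ to be specified. For $j\le j_0$, we have $\log T_j\lesssim\log^3H\le\lambda^{3m}$, where $m$ depends only on $\gamma$ and $M$. We now fix $N=9m+M+11$. Then the hypotheses of Lemma \ref{lm:sep} hold for all $j\le j_0$ and large $\lambda$. (We may assume $H\ge e^\lambda$.)

Suppose that $\|D_j\|_1\ge2C_1d$ for all $j\le j_0$. By \eqref{eq:interp} and the choice of $\pp$, we then have $\|D_j\|_\pp\le e\|D_j\|_1$. By Lemma \ref{lm:sep},
\[
\|D_j-\tau_{-T_j}(D_j)\|_\pp\ge\tfrac12\|D_j\|_1\ge\tfrac1{2e}\|D_j\|_\pp .
\]
Hence, by \eqref{eq:bcl},
\[
\|D_{j+1}\|_\pp^2\le\Big(1-\frac1{16e^2\log(H/d)}\Big)\|D_j\|_\pp^2 .
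\]
Since $\|D_0\|_\pp\le H$ and $H/d\le H^2$, this forces $\|D_j\|_\pp<d$ for some $j\le j_0$, provided that $C_2$ is large enough. This is a contradiction.

So $\|D_j\|_1<2C_1d$ for some $j$. Then $|h_D(X)|=|h_{D_j}(X)|\le2C_1d\,\|X\|$, and the proof of Theorem \ref{thm:blind} is complete. \qed

\section{Proof of Theorem \ref{thm:main}}\label{sec:main}

Let $X\in\Mo$ be conserved, and let $\xi$, $\eta$ be test vectors.

\subsection{Space-like components of the charge density}

\begin{proposition}\label{pr:space}
If $\widehat U\in C_c^\infty(\{|\nu|<|q|\})$, then $[\rho(U),X]=0$.
\end{proposition}

\begin{proof}
We write $U$ as a superposition of products of two probes. For $k,k'\in\R^3$, let
\[
q=k-k',\qquad\nu=|k|-|k'|,\qquad\sigma=|k|+|k'| .
\]
For fixed $q$, let $\varphi$ be the angle of $k$ around the axis $q$. Then
\[
dk=\frac{|k||k'|}{2|q|}\,d\sigma\,d\nu\,d\varphi\qquad\text{on }\ |\nu|<|q|<\sigma .
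\]
Fix $\psi\in C_c^\infty((\frac32,\frac52))$ with $\int\psi=1$, and define the $3\times3$ matrix
\[
\mathsf c(k,k')=\widehat U(q,\nu)\;\frac{\psi(\sigma/\lambda)}\lambda\;\frac{|q|}{\pi|k||k'|}\;\frac{\pi_k\pi_{k'}}{\operatorname{tr}(\pi_k\pi_{k'})} .
\]
Note that $\operatorname{tr}(\pi_k\pi_{k'})\ge1$. The kernel $\mathsf c$ is smooth, is supported well inside $S_\lambda\times S_\lambda$, and has bounded derivatives.

Expand $\mathsf c$ in a Fourier series on a cube of side $10\lambda$, and multiply each term by cutoff functions and by $\pi_k$, $\pi_{k'}$. This gives $\mathsf c=\sum_j\widehat u_j(k)\otimes\widehat u'_j(k')$. Here $u_j$ is a probe of positive frequency, $u_j'$ is one of negative frequency, and $\sum_j|u_j||u_j'|\lesssim\lambda^{C_3}$ with an absolute const $C_3$. By construction,
\[
\sum_ju_j\cdot u_j'=\iint\operatorname{tr}\mathsf c(k,k')\,e^{i(q\cdot x-\nu t)}\,dk\,dk'=U .
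\]

Take $M=C_3+1$, and let
\[
\mathcal O=\sum_j\big[\Phi^{-T_0}(u_j'),\Phi^{T_0}(u_j)\big].
\]
By the Jacobi identity and Theorem \ref{thm:blind}, with both choices of signs,
\begin{equation}\label{eq:O}
\la\eta,[\mathcal O,X]\xi\ra=O(\lambda^{-1}).
\end{equation}

We compute $\mathcal O\xi$ by Lemma \ref{lm:comm}, with $N$ large. The first term gives $c\,\xi$ for a number $c$, and the second gives $i\rho(U)\xi+o(1)$. In the third term, we sum over $j$ before estimating. Each product $ww'$ then becomes a function
\[
\iint\mathsf c_{ab}(k,k')\,\mathsf s(k,k')\,e^{i(q\cdot x-\nu r)}\,dk\,dk',
\]
where $\mathsf s$ is smooth on $k,k'\neq0$ and homogeneous of degree $\le-1$.

The components of $k$ parallel and perpendicular to $q$ have the sizes
\[
\frac{\sigma\nu+|q|^2}{2|q|}\qquad\text{and}\qquad\frac{\sqrt{(\sigma^2-|q|^2)(|q|^2-\nu^2)}}{2|q|}.
\]
So $k/\lambda$ and $k'/\lambda$ are smooth functions of $(q,\nu)\in\operatorname{supp}\widehat U$, locally in $q$ and uniformly in $\sigma$, $\varphi$ and $\lambda$. Therefore, the above function of $(r,x)$ is $O(\lambda^{-1})$ in every Schwartz seminorm. By \eqref{eq:mom}, the third term is $O(\lambda^{-1})$.

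Thus $(\mathcal O-c)\xi\to i\rho(U)\xi$. In the same way, $(\mathcal O-c)^*\eta\to(i\rho(U))^*\eta$. Now \eqref{eq:O} gives $\la\eta,[\rho(U),X]\xi\ra=0$ for all test vectors.
\end{proof}

\subsection{The remaining components}
Two probes of nearly equal frequency transfer only space-like energy-momentum. To reach the other components, we combine one probe with the operators just obtained. For a vector field $w$ in Schwartz space, the smeared current
\[
j(w)=\int\tau_t(v\cdot w+w\cdot v)\,dt
\]
is defined on test vectors, by \eqref{eq:mom}.

\begin{proposition}\label{pr:time}
If $\widehat U\in C_c^\infty(\R^4\setminus\{0\})$, then $[\rho(U),X]=0$.
\end{proposition}

\begin{proof}
Let $\bn$ be a unit vector and $\varepsilon\perp\bn$. Assume first that $\widehat U\in C_c^\infty(\{\nu>\bn\cdot q\})$. We claim that
\begin{equation}\label{eq:cur}
\la\eta,[j(\varepsilon U),X]\xi\ra=0 .
\end{equation}
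Let $V=\rho(U_\lambda)$, with $U_\lambda$ as in \eqref{eq:Ul}. Let $u$ be the probe of positive frequency with
\[
\widehat u_+(k)=\lambda^3\chi(\lambda(k-\lambda\bn))\,\pi_k\varepsilon,\qquad\chi\in C_c^\infty,\quad\int\chi=1 .
\]
Then $|u|\lesssim\lambda^5$, $\|\widehat u_+\|_{L^1}\lesssim1$ and $\|\bn\cdot u\|_\infty\lesssim\lambda^{-2}$. The functions $e^{-i\lambda(\bn\cdot x-t)}u$ are bounded together with their derivatives, and tend to $\varepsilon$ locally uniformly.

The factor $e^{-t^2/\lambda^{2\gamma}}$ convolves $\widehat U$ in $\nu$ with a Gaussian of width $\lambda^{-\gamma}$. Hence, up to an error of norm $O(e^{-c\lambda^{2\gamma}})$, the operator $V$ equals $\rho(U')$, where $\widehat{U'}$ is smooth and supported on points $(q-\lambda\bn,\nu-\lambda)$ with $(q,\nu)$ in a fixed compact subset of $\{\nu>\bn\cdot q\}$. For large $\lambda$, these points are space-like, because
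\[
|q-\lambda\bn|=\lambda-\bn\cdot q+O(\lambda^{-1})>|\nu-\lambda| .
\]
By Proposition \ref{pr:space}, $\|[V,X]\|\lesssim e^{-c\lambda^{2\gamma}}$.

Take $M=8$ and $\Phi=\Phi^{T_0}(u)$. By \eqref{eq:eom} and \eqref{eq:mom}, $\|\Phi\xi\|$ and $\|\Phi^*\eta\|$ are at most $e^{C\lambda^\gamma}$. In the identity
\[
[[\Phi,V],X]=[\Phi,[V,X]]-[V,[\Phi,X]],
\]
the first term on the right is therefore negligible. Theorem \ref{thm:blind} applies to the second. We obtain
\begin{equation}\label{eq:O2}
\la\eta,[[\Phi,V],X]\xi\ra=O(\lambda^{-3}).
\end{equation}

Let $Q(r)=\tau_r(U_\lambda)$ and $\theta=\theta_{T_0}$. Since $\Phi_r(u)$ commutes with $Q(r)$,
\[
[\Phi,V]=\iint_{r>r'}\big[((1-\theta)J_u)(r),Q(r')\big]-\iint_{r<r'}\big[(\theta J_u)(r),Q(r')\big].
\]
Apply \eqref{eq:two} with $N$ large. By linearity, the weights $1-\theta$ and $\theta$ add up to one, so that
\[
[\Phi,V]\,\xi=\int\big(J_u\widetilde Q+Q\widetilde{J_u}\big)(r)\,\xi\,dr+O(\lambda^{-3}).
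\]
On both amplitudes, $2i\Delta^{-1}$ acts as $-2i\lambda^{-2}+O(\lambda^{-3})$, and all other terms in $\widetilde Q$ and $\widetilde{J_u}$ are $O(\lambda^{-3})$. Every amplitude in $\widetilde Q$ is $e^{-i\lambda(\bn\cdot x-t)}$ times a Schwartz function. Commuting $u\cdot v$ through it costs no factor $\lambda$, because $\bn\cdot u=O(\lambda^{-2})$. Using $\nabla\cdot u=0$, we find
\[
\lambda^2[\Phi,V]\,\xi=-2i\,j(uU_\lambda)\,\xi+O(\lambda^{-1})\;\longrightarrow\;-2i\,j(\varepsilon U)\,\xi .
\]
The adjoint applied to $\eta$ is treated in the same way. Thus \eqref{eq:O2} gives \eqref{eq:cur}.

Given $(q,\nu)$ with $\nu>0$, there are two non-parallel unit vectors $\bn$ with $\nu>\bn\cdot q$. Their orthogonal complements span $\R^3$. By a partition of unity, $\la\eta,[j(w),X]\xi\ra=0$ whenever $\widehat w\in C_c^\infty(\{\nu>0\})$. Taking adjoints gives the same for $\nu<0$.

By \eqref{eq:comm}, we have the continuity equation $j(\nabla\psi)=-2\rho(\partial_t\psi)$ on test vectors. Hence $[\rho(U),X]=0$ if $\widehat U\in C_c^\infty(\{\nu\neq0\})$. This set and the space-like region cover $\R^4\setminus\{0\}$, so Proposition \ref{pr:space} completes the proof.
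\end{proof}

\subsection{Absence of conserved observables}
For $q\neq0$, the operator $e^{iq\cdot x}$ is a strong limit of operators $\rho(U)$ as in Proposition \ref{pr:time}. So $X$ commutes with all $e^{iq\cdot x}$.

As forms on $\Do$, $X$ commutes with $L$, and therefore with
\[
e^{-iq\cdot x}Le^{iq\cdot x}-L=q\cdot v+\tfrac12q^2 .
\]
Since $v_j\Do\subset\Do$, it commutes in the same sense with $K$, and thus with $L_f=L-K$. Because $\Do$ is a core for $L_f$, $X$ commutes with $e^{itL_f}$.

As $X$ commutes with $x$, it is the operator of multiplication by a function $X(x)\in\Ra$. For almost every $x$, the vector $X(x)\Omega_f$ lies in $\ker L_f=\C\Omega_f$. So $X(x)$ is a number, since $\Omega_f$ separates $\Ra$. By translation invariance, this number does not depend on $x$. This proves \underline{B.}

\subsection{Return to equilibrium}
Let $\mathsf L$ be the generator of $\tau$ in the GNS representation of $(\Mo,\omega)$, and let $E$ be an eigenvalue of $\mathsf L$. For suitable $B\in\Mo$, a weak limit point $X$ of $T^{-1}\int_0^Te^{-iEt}\tau_t(B)\,dt$ is non-zero. It satisfies $\tau_t(X)=e^{iEt}X$.

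By \underline{B.}, both $X^*X$ and $XX^*$ equal $\|X\|^2$. The KMS condition then forces $E=0$. Again by \underline{B.}, the kernel of $\mathsf L$ is $\C\Omega$. Hence $\mathsf L$ has purely continuous spectrum on $\Omega^\perp$.

If the restriction of $\varrho$ to $\Mo$ is the state of a vector $C'\Omega$ with $C'\in\Mo'$, then
\[
\varrho(\tau_t(B))=\la C'^*C'\Omega,e^{it\mathsf L}B\Omega\ra ,
\]
and \underline{C.} follows from Wiener's theorem. Such states are norm dense in the normal states on $\Mo$, because $\omega$ is faithful. This proves \underline{C.}

Space inversion preserves $L$ and $\Mo$ and changes the sign of $v$. By the uniqueness in \underline{A.}, $\omega(v)=0$. Apply the mean ergodic theorem to bounded truncations of $v_j$, and use \eqref{eq:D1} to remove the truncation. This gives
\[
\lim_{t\to\infty}\Big\|\frac1t\int_0^t\tau_s(v)\,\zeta\,ds\Big\|=0
\]
for $\zeta=\Omega$, and for every test vector $\zeta$. The first case is the first assertion of \underline{D.}

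In the second case, $\|\tau_t(x)\zeta\|=o(t)$. So the projections $\tau_t(\mathbf 1_{\{|x|>\delta t\}})$ tend to zero strongly on the closure of the test vectors. The action of $\M$ on this subspace is normal and faithful. Hence the projections tend to zero in every normal state.

This completes the proof of Theorem \ref{thm:main}. \qed

\end{document}
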